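\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[all]{xy}

\def\q{\mathbb{Q}}
\def\cd{\mathrm{cd}_{\mathbb{Q}}\,}
\def\gdf{\underline{\mathrm{gd}}\,}
\def\efin{\underline{E}G}
\def\gh{\mathcal{G}[H]}
\def\E{\mathcal{E}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{Main}{Main Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title[Totally disconnected groups of dimension one]{On classifying spaces for totally disconnected locally compact groups of cohomological dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a totally disconnected locally compact group has rational discrete cohomological dimension at most one if and only if it acts on a tree with compact open stabilizers. The group need not be compactly generated or unimodular. This answers a question of Castellano and Weigel.
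\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a totally disconnected locally compact group, a t.d.l.c.\ group for short. A $\q G$-module is discrete if all of its elements have open stabilizers. I. Castellano and T. Weigel showed in \cite{CW} that the category of discrete modules has enough projectives. The projective dimension of the trivial module is the rational discrete cohomological dimension, $\cd G$. Its geometric counterpart, $\gdf G$, is the least dimension of a classifying space $\efin$ for the compact open subgroups. One always has $\cd G\leq \gdf G$.

For discrete groups, dimension one is classical. J. Stallings \cite{Stallings} and R. Swan \cite{Swan} proved that groups of integral cohomological dimension one are free. M. Dunwoody \cite{Dunwoody79} proved that a group has rational cohomological dimension at most one exactly when it acts on a tree with finite stabilizers. Castellano and Weigel asked in \cite{CW} whether Dunwoody's theorem holds for t.d.l.c.\ groups, with compact open subgroups in place of finite ones.

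The answer was known to be positive in two cases. Castellano treated compactly presented groups in \cite{Castellano}. Later, Castellano, B. Marchionna and Weigel treated in \cite{CMW} the compactly generated groups whose compact open subgroups have bounded Haar measure; such groups are unimodular. Both proofs split the group repeatedly over compact open subgroups, as in the theorem of H. Abels \cite{Abels}, and the extra hypothesis serves to stop the process. We know of no earlier general result for non-discrete groups that are not compactly generated. The question concerns ordinary projective resolutions over $\q$, so its hypothesis is a priori much weaker than a bound on a Bredon dimension; see \cite{CMN} and \cite{GMP} for those invariants.

A t.d.l.c.\ group is the commensurator of each of its compact open subgroups. Commensurators are also the main difficulty in the construction of classifying spaces by W. L\"uck and M. Weiermann \cite{LW}. For mapping class groups, D. Juan-Pineda and A. Trujillo-Negrete overcame it in \cite{JT} in two steps. They pass to a unique maximal subgroup, which turns the commensurator into a normalizer, and then assemble the classifying space by a pushout. Our proof has a similar shape, although $G$ may have no compact open normal subgroup. We pass to the unique maximal subgroup on which a certain derivation has a prescribed support. Maximality makes this subgroup the full stabilizer of a vertex, and $\efin$ is assembled by a well-ordered sequence of pushouts.

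Sections \ref{sec-classif} and \ref{sec-cuts} contain the background on classifying spaces and on cuts in graphs. In Section \ref{sec-cuts} we also prove the following.

\begin{proposition}\label{intro-tree}
Let $L$ be a t.d.l.c.\ group generated by an open subgroup $H$ and a finite set. Let $E$ be an $L$-set with compact open stabilizers and $c\colon L\to\q[E]$ a derivation vanishing on $H$. Then there is an $L$-tree with compact open edge stabilizers whose vertex set maps equivariantly to $\q[E]$, for the affine action defined by $c$.
\end{proposition}

From Proposition \ref{intro-tree} we obtain the compactly generated case.

\begin{theorem}\label{intro-cg}
A compactly generated t.d.l.c.\ group $G$ with $\cd G\leq 1$ acts on a tree with compact open stabilizers and finite quotient.
\end{theorem}

Our main result removes compact generation as well.

\begin{Main}
Let $G$ be a t.d.l.c.\ group. The following are equivalent:
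\begin{enumerate}
\item[(1)] $\cd G\leq 1$;
\item[(2)] $\gdf G\leq 1$, that is, $G$ acts on a tree with compact open stabilizers;
\item[(3)] $G$ is the fundamental group of a graph of profinite groups in which the edge groups embed as open subgroups of the vertex groups.
\end{enumerate}
\end{Main}

The passage from Theorem \ref{intro-cg} to the Main Theorem rests on the maximal subgroups studied in Section \ref{sec-max}; see Proposition \ref{prop-chain}.

\begin{proposition}
If $\cd G\leq 1$, then $G$ is the union of a continuous well-ordered chain of open subgroups $H_\alpha$ such that $H_0$ is compact, $H_{\alpha+1}$ is generated by $H_\alpha$ and a finite set, and $H_\alpha$ is the kernel of a derivation into a permutation module with compact open stabilizers.
\end{proposition}

Section \ref{sec-gd} contains the proofs of the two theorems and two further results. We determine when the classifying space that L\"uck and Weiermann attach to a commensurator is a tree (Corollary \ref{cor-comm}). We also prove that t.d.l.c.\ groups of type $\mathrm{FP}_2$ over $\q$ are accessible (Theorem \ref{thm-acc}).

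Our main external tool is the structure tree theorem of W. Dicks and Dunwoody \cite{DD}. Proposition \ref{intro-tree} is an analogue of the finitely generated case of their Almost Stability Theorem, and the use of kernels of derivations goes back to \cite{Dunwoody79}. The proof of the Main Theorem never counts edges, ranks or covolumes. This is why it needs neither unimodularity nor a bound on the compact open subgroups.

\section{Classifying Spaces for Proper Actions}\label{sec-classif}

Let $G$ be a t.d.l.c.\ group. A $G$-set is \emph{proper} if its stabilizers are compact and open. We will often use that a compact subset of $G$ meets only finitely many cosets of an open subgroup. A \emph{$G$-tree} is a tree on which $G$ acts without inversions and with open stabilizers. It is \emph{proper} if its vertex set is proper.

\begin{defi}
A model for $\efin$ is a $G$-CW-complex with compact open isotropy groups in which every compact open subgroup has a contractible fixed point set. The least dimension of a model is $\gdf G$.
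\end{defi}

A group with a finite orbit in a tree, acting without inversions, fixes a non-empty subtree. Hence the models of dimension at most one are the proper $G$-trees.

\begin{thm}\cite{CW}\label{thm-cw}
If $E$ is a proper $G$-set, then $\q[E]$ is projective in the category of discrete $\q G$-modules. Every discrete module is a quotient of such a module.
\end{thm}

So the cellular chain complex of a proper $G$-tree shows that $\cd G\leq 1$. If $H\leq G$ is open, proper $G$-sets are proper $H$-sets, and therefore
\begin{align}\label{eq-sub}
\cd H\leq \cd G.
\end{align}

A \emph{derivation} into a module $M$ is a map $c\colon G\to M$ with $c(gh)=c(g)+gc(h)$. Its \emph{kernel} $\{g\mid c(g)=0\}$ is a subgroup.

Suppose that $\cd G\leq 1$. Fix a compact open subgroup $U$, and let $v_0\in G/U$ be the trivial coset. The kernel $I$ of the augmentation $\q[G/U]\to\q$ is projective. By Theorem \ref{thm-cw} there are a proper $G$-set $E$ and homomorphisms
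\[
\partial\colon \q[E]\to I,\qquad s\colon I\to\q[E],\qquad \partial s=\mathrm{id}.
\]
Then $d(g)=s(gv_0-v_0)$ is a derivation $G\to \q[E]$ with kernel $U$, and
\begin{align}\label{eq-d}
\partial d(g)=gv_0-v_0 .
\end{align}

\subsection{Constructing models from models for the vertex groups}

The next lemma plays the role that the pushout of \cite[Thm.~2.3]{LW} has in \cite{JT}.

\begin{lem}\label{lem-pushout}
Let $T$ be a $G$-tree with compact edge stabilizers. For each $x$ in a set of representatives of the vertex orbits, let $T_x$ be a proper $G_x$-tree. Then there is a proper $G$-tree that contains $\coprod_x G\times_{G_x}T_x$ as a $G$-subgraph.
\end{lem}

\begin{proof}
The forest $\coprod_x G\times_{G_x}T_x$ has one component over each vertex of $T$. Let $\epsilon$ range over representatives of the edge orbits of $T$. Since $G_\epsilon$ is compact, it fixes a vertex in the component over each endpoint of $\epsilon$. Choices of such vertices define the upper map in the $G$-pushout
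\[
\xymatrix{
\coprod_\epsilon G/G_\epsilon\times\{0,1\}\ar[r]\ar[d] & \coprod_x G\times_{G_x}T_x\ar[d]\\
\coprod_\epsilon G/G_\epsilon\times[0,1]\ar[r] & T'.
}
\]
Collapsing the components of the forest turns $T'$ into $T$, so $T'$ is a tree. Its vertices are those of the forest, so it is proper.
\end{proof}

\begin{defi}
Let $H$ be an open subgroup of a t.d.l.c.\ group $L$. We say that $L$ is \emph{finitely generated over} $H$ if it is generated by $H$ and a finite set.
\end{defi}

Thus $L$ is compactly generated if and only if it is finitely generated over a compact open subgroup.

\begin{lem}\label{lem-vertex}
Let $L$ be finitely generated over an open subgroup $H$. Let $T$ be an $L$-tree with compact edge stabilizers, and let $x_0$ be a vertex fixed by $H$. Suppose that $T$ is the convex hull of $Lx_0$. Then
\begin{enumerate}
\item[(i)] $L\backslash T$ is finite;
\item[(ii)] $L_{x_0}$ is finitely generated over $H$;
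\item[(iii)] $L_x$ is compactly generated for every vertex $x\notin Lx_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $L=\langle H,s_1,\dots,s_r\rangle$. The translates of $x_0$ and of the segments $[x_0,s_ix_0]$ form a connected invariant subgraph, which must be $T$. This gives (i).

By Bass--Serre theory \cite{Serre}, $L$ is the fundamental group of a finite graph of groups with compact edge groups, one of whose vertex groups is $L_{x_0}$. Write each $s_i$ as a word in stable letters and elements of vertex groups. For a vertex group $L_y$, let $L'_y\leq L_y$ be generated by the incident edge groups, by the letters of these words taken from $L_y$, and also by $H$ when $y=x_0$.

The groups $L'_y$, with the same edge groups, form a graph of groups whose fundamental group maps onto $L$. A reduced word for it is reduced for the original graph of groups. By the normal form theorem, $L'_y=L_y$ for every $y$. This proves (iii). It also proves (ii), because each edge group at $x_0$ meets only finitely many cosets of $H$.
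\end{proof}

\section{Cuts and Structure Trees}\label{sec-cuts}

Let $X$ be a connected graph with vertex set $VX$. It need not be locally finite, and it may have loops and multiple edges. For $A\subset VX$, let $\delta A$ be the set of edges with exactly one endpoint in $A$. A \emph{cut} is a non-empty proper subset $A$ with $\delta A$ finite. It is \emph{tight} if both $A$ and its complement span connected subgraphs.

The following is \cite[Thm.~II.2.20]{DD}, combined with the construction of a tree from a nested set in \cite[Sec.~II.1]{DD}. See also \cite{TW}.

\begin{thm}\label{thm-dd}
Let a group $L$ act on a connected graph $X$. There are $L$-invariant sets $\E_1\subset\E_2\subset\cdots$ of tight cuts, closed under complements, with the following properties for each $n\geq1$.
\begin{enumerate}
\item[(i)] Every $A\in\E_n$ has $|\delta A|\leq n$, and every cut $B$ with $|\delta B|\leq n$ is a Boolean combination of finitely many members of $\E_n$.
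\item[(ii)] There are a tree $T_n$, on which $L$ acts possibly with inversions, and an $L$-map $\nu\colon VX\to VT_n$. Sending an oriented edge of $T_n$ to the $\nu$-preimage of the half-tree into which it points is a bijection from the oriented edges onto $\E_n$.
\end{enumerate}
\end{thm}

Since both sides of a cut are non-empty, $T_n$ is the convex hull of $\nu(VX)$.

\begin{lem}\label{lem-edge}
If $L$ is a t.d.l.c.\ group and the edges of $X$ form a proper $L$-set, then the oriented edges of $T_n$ form a proper $L$-set.
\end{lem}

\begin{proof}
Let $A\in\E_n$. Its stabilizer preserves the finite non-empty set $\delta A$, so it lies in a compact set. An element that fixes each edge of $\delta A$, together with its endpoints, preserves both components of $X-\delta A$ and hence preserves $A$. So the stabilizer is open. An open subgroup is closed, so it is also compact.
\end{proof}

\subsection{Trees from derivations}

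We now prove a precise form of Proposition \ref{intro-tree}. For $m\in\q[E]$ and $e\in E$, we write $\langle m,e\rangle$ for the coefficient of $e$ in $m$.

\begin{prop}\label{prop-tree}
Let $L$ be a t.d.l.c.\ group that is finitely generated over an open subgroup $H$. Let $E$ be a proper $L$-set and $c\colon L\to\q[E]$ a derivation vanishing on $H$. Then there are an $L$-tree $T$ with compact edge stabilizers, a vertex $x_0$ fixed by $H$ such that $T$ is the convex hull of $Lx_0$, and a map $\Phi\colon VT\to\q[E]$ such that
\begin{align}\label{eq-phi}
\Phi(x_0)=0,\qquad \Phi(gx)=c(g)+g\Phi(x)\quad\text{for all } g\in L,\ x\in VT.
\end{align}
In particular, if $H$ is the kernel of $c$, then $L_{x_0}=H$.
\end{prop}

\begin{proof}
Write $L=\langle H,s_1,\dots,s_r\rangle$, and choose compact open subgroups $U_i\leq H\cap s_iHs_i^{-1}$. Let $X$ be the graph with vertex set $L/H$ and edge set $\coprod_i L/U_i$, where the edge $gU_i$ joins $gH$ to $gs_iH$. It is connected, and its edge set is proper.

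\textbf{Step 1.} \emph{Cuts of bounded size.} For $e\in E$, define
\[
f_e\colon VX\to\q,\qquad f_e(gH)=\langle c(g),e\rangle .
\]
This is well defined because $c$ vanishes on $H$. The derivation identity gives
\begin{align}\label{eq-equiv}
f_{ge}(gw)-f_{ge}(gv)=f_e(w)-f_e(v)\qquad\text{for } g\in L,\ v,w\in VX.
\end{align}
Along the edge $gU_i$, the function $f_e$ changes by $\langle c(s_i),g^{-1}e\rangle$. Let $E_0$ be the union of the finitely many orbits that meet the support of some $c(s_i)$. If $e\notin E_0$, then $f_e=0$.

Let $e\in E_0$. The set of $g$ for which $g^{-1}e$ lies in the support of $c(s_i)$ is a finite union of cosets of the compact group $L_e$. Hence $f_e$ changes along only finitely many edges. By (\ref{eq-equiv}) their number depends only on the orbit of $e$, so it is bounded by some $n\geq1$ independent of $e$. Since $X$ is connected, $f_e$ takes finitely many values, and each of its fibres $B$ has $|\delta B|\leq n$.

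Let $T_n$ and $\nu$ be given by Theorem \ref{thm-dd}, and put $x_0=\nu(H)$. By Lemma \ref{lem-edge}, the oriented edges of $T_n$ have compact open stabilizers.

\textbf{Step 2.} \emph{Extending the functions to the tree.} Call a function $\theta$ from the oriented edges of $T_n$ to $\q$ \emph{adapted to $e$} if it is finitely supported, changes sign when an edge is reversed, and satisfies
\begin{align}\label{eq-adapted}
f_e(w)-f_e(v)=\sum_{\epsilon\in[\nu(v),\nu(w)]}\theta(\epsilon)\qquad\text{for all } v,w\in VX .
\end{align}
Here the sum runs over the oriented edges of the geodesic.

By Theorem \ref{thm-dd}(i), $f_e=F\circ\nu$ for a function $F$ on $VT_n$ that is constant on the components of the complement of finitely many edges. The coboundary of $F$ is adapted to $e$. By (\ref{eq-equiv}), if $\theta$ is adapted to $e$, then $g\theta$ is adapted to $ge$. The orbit of $\theta$ under the compact group $L_e$ is finite, and its average is adapted to $e$ and fixed by $L_e$. Doing this for one $e$ in each orbit, we obtain adapted functions $\theta_e$ with
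\[
\theta_{ge}=g\theta_e\quad\text{for all } g\in L,\ e\in E,\qquad \theta_e=0\quad\text{for } e\notin E_0 .
\]

\textbf{Step 3.} \emph{The map $\Phi$.} For an oriented edge $\epsilon$, put
\[
\omega(\epsilon)=\sum_{e\in E}\theta_e(\epsilon)\,e .
\]
This sum is finite. Indeed, fix $e\in E_0$. The set of $g$ with $\theta_{ge}(\epsilon)=\theta_e(g^{-1}\epsilon)\neq0$ is a finite union of cosets of the compact group $L_\epsilon$, so only finitely many points $ge$ occur. Moreover, $E_0$ has finitely many orbits.

The map $\omega$ is equivariant and changes sign when an edge is reversed. Define $\Phi(x)$ as the sum of $\omega$ along $[x_0,x]$. By (\ref{eq-adapted}),
\[
\Phi(gx_0)=\sum_{e\in E}\bigl(f_e(gH)-f_e(H)\bigr)e=c(g).
\]
The sum of $\omega$ along $[gx_0,gx]$ is $g\Phi(x)$, and (\ref{eq-phi}) follows.

Finally, let $T$ be the barycentric subdivision of $T_n$. At the midpoint of an edge, define $\Phi$ as the mean of its values at the two endpoints. Then $T$ is an $L$-tree with compact edge stabilizers, it is the convex hull of $Lx_0$, and (\ref{eq-phi}) still holds. If $gx_0=x_0$, then $c(g)=\Phi(gx_0)=0$, which gives the last assertion.
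\end{proof}

\section{Maximal Subgroups}\label{sec-max}

Throughout this section $\cd G\leq1$, and $U$, $v_0$, $E$, $\partial$ and $d$ are as in Section \ref{sec-classif}.

\begin{defi}
For a $G$-invariant subset $S\subset E$, put
\[
H(S)=\{g\in G\mid d(g)\in\q[S]\}.
\]
\end{defi}

This is the kernel of the derivation $d_S\colon G\to\q[E- S]$ obtained from $d$ by discarding the coordinates in $S$. It is therefore a subgroup, and it is the unique maximal subgroup on which $d$ is supported in $S$. It contains $U$, so it is open. We have $H(\emptyset)=U$ and $H(E)=G$.

For a subgroup $L$ with $U\leq L\leq G$, let $I(L)$ be the kernel of $\q[G/U]\to\q[G/L]$. It is a $G$-submodule, and
\begin{align}\label{eq-IL}
gv_0-v_0\in I(L)\quad\Longleftrightarrow\quad g\in L .
\end{align}

For each $e\in E$ there is a finite set $F_e\subset G$ with
\begin{align}\label{eq-Fe}
\partial e\in I(\langle U,F_e\rangle).
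\end{align}
Indeed, $\partial e$ has augmentation zero, so we may take representatives of the cosets in its support. Since $I(\langle U,F_e\rangle)$ is a submodule, we can and do choose $F_e$ to depend only on the orbit of $e$.

\begin{defi}
An invariant subset $S\subset E$ is \emph{saturated} if $F_e\subset H(S)$ for every $e\in S$.
\end{defi}

The empty set is saturated, and so is the union of a chain of saturated sets.

\begin{lem}\label{lem-fg}
Let $S\subset S'$ be invariant subsets of $E$. Suppose that $S$ is saturated and that $S'-S$ consists of finitely many orbits. Then $H(S')$ is finitely generated over $H(S)$.
\end{lem}

\begin{proof}
Let $L$ be generated by $H(S)$ and the sets $F_e$ with $e\in S'-S$. It is finitely generated over $H(S)$. Since $S$ is saturated, $L$ contains $F_e$ for every $e\in S'$. Thus $\partial(\q[S'])\subset I(L)$ by (\ref{eq-Fe}).

If $g\in H(S')$, then $gv_0-v_0=\partial d(g)\in I(L)$ by (\ref{eq-d}), and so $g\in L$ by (\ref{eq-IL}). Hence
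\[
H(S)\leq H(S')\leq L .
\]
Apply Proposition \ref{prop-tree} to $L$, its subgroup $H(S')$ and the restriction of $d_{S'}$, whose kernel is $H(S')$. We obtain an $L$-tree with compact edge stabilizers, which is the convex hull of the orbit of a vertex with stabilizer exactly $H(S')$. Now apply Lemma \ref{lem-vertex}(ii) with the subgroup $H(S)$.
\end{proof}

\begin{prop}\label{prop-chain}
There are an ordinal $\kappa$ and an increasing chain $(H_\alpha)_{\alpha\leq\kappa}$ of open subgroups of $G$ such that:
\begin{enumerate}
\item[(i)] $H_0=U$, $H_\kappa=G$, and $H_\lambda=\bigcup_{\alpha<\lambda}H_\alpha$ for limit ordinals $\lambda$;
\item[(ii)] $H_{\alpha+1}$ is finitely generated over $H_\alpha$ for $\alpha<\kappa$;
\item[(iii)] each $H_\alpha$ is the kernel of a derivation from $G$ to the permutation module of a proper $G$-set.
\end{enumerate}
\end{prop}

\begin{proof}
We define an increasing chain of invariant subsets $S_\alpha\subset E$, with $S_0=\emptyset$ and with unions at limit ordinals, so that $S_\lambda$ is saturated whenever $\lambda$ is zero or a limit ordinal.

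Suppose that $S_\lambda$ has been defined for such a $\lambda$. If $S_\lambda=E$, put $\kappa=\lambda$ and stop. Otherwise, obtain $S_{\lambda+1}$ by adding one new orbit. For $n\geq1$, obtain $S_{\lambda+n+1}$ from $S_{\lambda+n}$ by adding all orbits that meet the support of $d(f)$ for some $f\in F_e$ and $e\in S_{\lambda+n}$. Points $e\in S_\lambda$ contribute nothing new, because $S_\lambda$ is saturated. By induction, $S_{\lambda+n}-S_\lambda$ has finitely many orbits for every $n$. The union $S_{\lambda+\omega}$ is saturated by construction. At all other limit ordinals we take the union of a chain of saturated sets. Since $S_{\lambda+\omega}\neq S_\lambda$, the process stops.

Put $H_\alpha=H(S_\alpha)$. Property (iii) holds with the derivation $d_{S_\alpha}$. Property (i) holds because each $d(g)$ has finite support. For (ii), write $\alpha=\lambda+n$ with $\lambda$ zero or a limit ordinal. By Lemma \ref{lem-fg}, $H_{\alpha+1}$ is finitely generated over $H_\lambda$, and hence over $H_\alpha$.
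\end{proof}

\section{Geometric Dimension}\label{sec-gd}

\subsection{Compactly generated groups}

\begin{proof}[Proof of Theorem \ref{intro-cg}]
The group $G$ is finitely generated over $U$, and $d$ vanishes on $U$. Let $T$ and $\Phi$ be given by Proposition \ref{prop-tree}. For a vertex $x$, put
\[
\mu(x)=v_0+\partial\Phi(x)\in\q[G/U].
\]
This element has augmentation one, so its support is finite and non-empty. By (\ref{eq-phi}) and (\ref{eq-d}),
\[
\mu(gx)=v_0+(gv_0-v_0)+g\,\partial\Phi(x)=g\mu(x).
\]
Thus $G_x$ preserves a finite non-empty subset of $G/U$, so it lies in a compact set. Being open, it is closed, and hence compact. So $T$ is proper. Its quotient is finite by Lemma \ref{lem-vertex}(i).
\end{proof}

\subsection{The general case}

\begin{prop}\label{prop-extend}
Let $L$ be a t.d.l.c.\ group with $\cd L\leq1$. Let $H$ be an open subgroup that is the kernel of a derivation into the permutation module of a proper $L$-set, and suppose that $L$ is finitely generated over $H$. Then for every proper $H$-tree $Y$ there is a proper $L$-tree containing $L\times_HY$ as an $L$-subgraph.
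\end{prop}

\begin{proof}
Let $T$ and $x_0$ be given by Proposition \ref{prop-tree}, so that $L_{x_0}=H$. For $x\notin Lx_0$, the open subgroup $L_x$ is compactly generated by Lemma \ref{lem-vertex}(iii), and $\cd L_x\leq1$ by (\ref{eq-sub}). By Theorem \ref{intro-cg} there is a proper $L_x$-tree $T_x$. Apply Lemma \ref{lem-pushout} with these trees and with $T_{x_0}=Y$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Conditions (2) and (3) are equivalent by Bass--Serre theory \cite{Serre}. The isomorphism that it provides is a homeomorphism, because the vertex groups are open on both sides. We saw in Section \ref{sec-classif} that (2) implies (1).

Assume (1), and let $(H_\alpha)_{\alpha\leq\kappa}$ be the chain of Proposition \ref{prop-chain}. We construct proper $H_\alpha$-trees $Y_\alpha$ such that, for all $\beta\leq\alpha$:
\begin{enumerate}
\item[(a)] $Y_\beta$ is a subtree of $Y_\alpha$, and the inclusion is $H_\beta$-equivariant;
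\item[(b)] the stabilizer in $H_\alpha$ of any vertex of $Y_\beta$ is contained in $H_\beta$.
\end{enumerate}
Let $Y_0$ be a point, which is proper because $H_0$ is compact.

Suppose that $Y_\alpha$ is given. By (\ref{eq-sub}) and Proposition \ref{prop-chain}, we may apply Proposition \ref{prop-extend} to $H_\alpha\leq H_{\alpha+1}$. It gives a proper $H_{\alpha+1}$-tree $Y_{\alpha+1}$ containing $H_{\alpha+1}\times_{H_\alpha}Y_\alpha$. An element that fixes a vertex of $Y_\alpha$ lies in $H_\alpha$, so (a) and (b) are preserved.

For a limit ordinal $\lambda$, put $Y_\lambda=\bigcup_{\alpha<\lambda}Y_\alpha$. This is a tree on which $H_\lambda=\bigcup_{\alpha<\lambda}H_\alpha$ acts without inversions, and (a) and (b) hold. By (b), a vertex of $Y_\beta$ has the same stabilizer in $H_\lambda$ as in $H_\beta$, and this stabilizer is compact and open. So $Y_\lambda$ is proper.

The tree $Y_\kappa$ is a proper $G$-tree, which proves (2).
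\end{proof}

\subsection{Commensurators in discrete groups}

Let $H$ be a subgroup of a discrete group $\Gamma$, and let $N=N_\Gamma[H]$ be its commensurator. Consider the family
\[
\gh=\{K\leq N\mid [K:K\cap H]<\infty\}.
\]
For $H$ infinite virtually cyclic, this is the family that appears in the pushout of \cite{LW}. In \cite{JT}, its classifying space is obtained from a Weyl group, after showing that $N$ is a normalizer.

In general, the place of the Weyl group is taken by the Belyaev completion $\widehat N$ of the pair $(N,H)$; see \cite{RW}. This is a t.d.l.c.\ group with a homomorphism $N\to\widehat N$ of dense image. Taking preimages is a bijection from its compact open subgroups onto the subgroups of $N$ commensurable with $H$. Consequently, restriction identifies proper $\widehat N$-sets, and the maps between them, with $N$-sets whose stabilizers are commensurable with $H$.

\begin{cor}\label{cor-comm}
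There is a model for $E_{\gh}N$ of dimension at most one if and only if $\cd\widehat N\leq1$.
\end{cor}

\begin{proof}
If $\cd\widehat N\leq1$, the Main Theorem gives an $N$-tree whose stabilizers are commensurable with $H$. Every $K\in\gh$ has finite orbits in it, and so fixes a non-empty subtree. Hence this tree is a model.

Conversely, let $T$ be a tree that is a model. The fixed sets of the finite index subgroups of $H$ form a directed family of non-empty subtrees. Their union is an $N$-invariant subtree whose stabilizers are commensurable with $H$. It is therefore a proper $\widehat N$-tree.
\end{proof}

\subsection{Accessibility}

Let $G$ be compactly generated. A \emph{Cayley--Abels graph} for $G$ is a connected, locally finite, $G$-invariant simplicial graph with vertex set $G/U$, where $U$ is compact and open. The group is \emph{accessible} if there is an $n$ such that any two ends of such a graph are separated by a cut $A$ with $|\delta A|\leq n$. By \cite{KM}, this is equivalent to $G$ being the fundamental group of a finite graph of groups with compact open edge groups and with vertex groups that have at most one end.

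A t.d.l.c.\ group is of type $\mathrm{FP}_2$ if $\q$ has a resolution by projective discrete modules that are finitely generated in degrees at most two. Such a group is compactly generated \cite{CW}. Accessibility was known for compactly presented groups \cite{Cornulier}. The argument below is a rational version of those of Dunwoody \cite{Dunwoody85} and M. Hamann \cite{Hamann}.

\begin{thm}\label{thm-acc}
Every t.d.l.c.\ group of type $\mathrm{FP}_2$ is accessible.
\end{thm}

\begin{proof}
Let $X_0$ be a Cayley--Abels graph, and write $G=\langle U,s_1,\dots,s_r\rangle$. By Schanuel's lemma, the rational cycle space of $X_0$ is a finitely generated module. So it is spanned by cycles of length at most some $\ell\geq 1$. Joining all vertices at distance at most $\ell$, we obtain a Cayley--Abels graph $X\supset X_0$ whose rational cycle space is spanned by triangles. Let $\tau$ be the number of orbits of triangles in $X$. Let $\E_n$, $T_n$ and $\nu$ be given by Theorem \ref{thm-dd} for $X$.

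\textbf{Step 1.} \emph{$T_n$ has at most $1+\tau$ orbits of vertices.} Suppose that a vertex $x$ is neither in $\nu(VX)$ nor the median of the images of the vertices of a triangle. The preimages of the branches at $x$ partition $VX$ into tight cuts, and each triangle meets at most two of them. Choose two of these cuts, $B$ and $B'$, that are joined by an edge.

Consider the cochain with value $1$ on edges from $B$ to $B'$, value $-1$ on their reverses, and value $0$ elsewhere. It vanishes on every triangle, so it is the coboundary of a function. That function is constant on $B$ and on its complement, since both are connected. Hence every edge leaving $B$ ends in $B'$. By symmetry, every edge leaving $B'$ ends in $B$. Thus $B'$ is the complement of $B$. Two distinct edges at $x$ then induce the same partition of $VX$, which contradicts Theorem \ref{thm-dd}(ii).

\textbf{Step 2.} \emph{$T_n$ has at most $r+\tau$ orbits of edges.} Let $\Lambda$ be the connected graph whose vertices and edges are the orbits of vertices and of unoriented edges of $T_n$. An inverted edge gives a loop. Put $x_0=\nu(U)$, and send $g\in G$ to the modulo $2$ chain in $\Lambda$ traced by $[x_0,gx_0]$. This defines a homomorphism $G\to H_1(\Lambda;\mathbb{F}_2)$ that vanishes on $U$. It is onto, because a closed path in $\Lambda$ based at the orbit of $x_0$ lifts to a path from $x_0$ to one of its translates. So $H_1(\Lambda;\mathbb{F}_2)$ has dimension at most $r$, and the claim follows from Step 1.

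The bound in Step 2 does not depend on $n$, so the chain $\E_1\subset\E_2\subset\cdots$ is constant from some $n_0$ on. Two distinct ends are separated by a cut, which is a Boolean combination of finitely many members of $\E_{n_0}$. One of these members separates the two ends, and its coboundary has at most $n_0$ edges.
\end{proof}

\end{document}
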